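\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Inverse modified metrics for realization of chaotic geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An area-preserving map can be perturbed at will, but the Poincar\'e map of a geodesic flow can be changed only through the metric. We introduce inverse modified metrics to overcome this restriction on surfaces. It is shown that, near a geodesic with enough conjugate points, every area-preserving map close to the Poincar\'e map is exactly the Poincar\'e map of a nearby conformal metric. Together with a theorem of Berger and Turaev, this implies that every metric on a closed surface with a non-hyperbolic closed geodesic is a $C^\infty$ limit of metrics of positive Liouville entropy. In particular, there are smooth convex surfaces of positive curvature whose geodesic flow has positive Liouville entropy. Furthermore, metrics of positive Liouville entropy are $C^2$ dense on every closed surface, and they accumulate in the $C^\infty$ topology at the round sphere and the standard flat torus of every dimension $n\ge2$.
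\end{abstract}

\section{Introduction}

Geodesic flows are basic models of conservative chaos. A natural measure of their chaos is the entropy of the Liouville measure, which is positive exactly when a set of geodesics of positive volume is exponentially unstable \cite{pesin}. Negative curvature produces such instability. It is also responsible for the examples on the two-sphere due to Donnay \cite{donnay} and to Burns and Gerber \cite{burnsgerber}, in which a negatively curved region is closed up by focusing caps. Whether a metric of positive curvature can have positive Liouville entropy is a long-standing question; see the problem list \cite{burnsmatveev}. To our knowledge it has remained open, as has the corresponding question for Riemannian metrics close to a round or a flat one.

Two kinds of partial results are available. The first concerns topological entropy, which is positive for some, and indeed for generic, positively curved spheres \cite{kw94,kw02,cp}; see \cite{bfls} for a recent counterpart for analytic billiards. The horseshoes found there have measure zero. The second leaves the Riemannian class. Burago and Ivanov \cite{bi} obtained positive Liouville entropy by a Finsler perturbation of the round four-sphere, Chen \cite{chen} treated Finsler tori, and Burago, Chen and Ivanov \cite{bci} treated Hamiltonian perturbations of integrable systems. Their strategy is to insert a chaotic map as a Poincar\'e map, and suitable maps of the disc are supplied by the solution of Herman's conjecture by Berger and Turaev \cite{bt}. The insertion uses perturbations localized in phase space. A Riemannian perturbation is never localized in this way, since it acts on every geodesic through its support. The established perturbation tools for metrics prescribe the derivative \cite{cp} or a finite jet \cite{kt} of a Poincar\'e map at one point. This is not enough for the delicate construction of \cite{bt}.

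Our construction resembles the inverse modified differential equation (IMDE) of Zhu, Jin, Zhu and Tang \cite{imde}, which builds on the modifying integrators of \cite{chv} and has recently been used for learning Hamiltonians \cite{hu}. There, a rule that turns a vector field into a map is fixed, together with a target map, and the vector field is modified until the rule returns the target. The modification is computed recursively from the defect. If both maps are symplectic, the leading part of the defect is Hamiltonian. We pose a similar problem for the rule that turns a metric into a Poincar\'e map, and we call the solution an inverse modified metric.

Two new difficulties appear. For a numerical integrator the correction is the defect itself, whereas here it is found by inverting a ray transform over a thin bundle of geodesics. Conjugate points make this inversion possible. Moreover, a truncated series with a small error, which suffices in \cite{imde}, does not suffice for entropy. We obtain an exact solution by recomputing the linearization at each step and truncating in frequency. The combination of a ray transform with a Nash--Moser iteration goes back to Guillemin's work on Zoll surfaces \cite{guillemin}. The main statements are the following.
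\begin{itemize}
\item Near a geodesic with enough conjugate points on a surface, all small area-preserving perturbations of the Poincar\'e map are realized exactly by small conformal perturbations of the metric.
\item A metric on a closed surface that has a non-hyperbolic closed geodesic is a $C^\infty$ limit of conformal metrics of positive Liouville entropy.
\item For every $n\ge2$, positive Liouville entropy occurs arbitrarily $C^\infty$ close to the round $S^n$, hence in positive sectional curvature, and arbitrarily $C^\infty$ close to the flat torus $\R^n/\Z^n$.
\item On every closed surface, metrics of positive Liouville entropy are $C^2$ dense.
\end{itemize}

Section \ref{sec:pre} fixes notation and states the results that we quote. Section \ref{sec:imm} constructs inverse modified metrics as formal series. Section \ref{sec:exact} gives the exact realization theorem and its consequence for entropy. Examples are discussed in Section \ref{sec:ex}, and Section \ref{sec:sum} concludes. The longer proofs are in the appendices.

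\section{Preliminaries}\label{sec:pre}

All manifolds, metrics and maps are $C^\infty$. We write $\norm{\cdot}_s$ for the $C^s$ norm, with $s$ an integer, and $D_r\subset\R^2$ for the closed disc of radius $r$ about the origin. Points of the phase plane are $z=(y,p)$. The Hamiltonian vector field of a function $h$ is $X_h=(\partial_ph,-\partial_yh)$. A map is area-preserving if its Jacobian determinant is $1$.

\subsection{Geodesics on surfaces: brief review}

Let $\gamma:[0,T]\to M$ be a unit speed geodesic of a surface $(M,g)$, with unit normal field $n(t)$. The Fermi map $\Phi(t,y)=\exp_{\gamma(t)}(y\,n(t))$ is an immersion for small $|y|$, and
\[
\Phi^*g=G(t,y)^2dt^2+dy^2,\qquad G=1-\tfrac12K(t)y^2+O(y^3),
\]
where $K(t)$ is the curvature at $\gamma(t)$.

\textbf{Poincar\'e map.} For a small function $v$ on $M$ put $g_v=(1+2v)g$. The geodesics of $g_v$ near $\gamma$ are graphs $y(t)$. The Legendre transform of the length integrand $\sqrt{1+2v}\sqrt{G^2+\dot y^2}$ shows that they solve Hamilton's equations, with time $t$, for
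\begin{equation}\label{eq:H}
H=-G\sqrt{1+2v-p^2}.
\end{equation}
The map $\cP_v$ from time $0$ to time $T$ is area-preserving. Suppose that $\gamma$ is closed, with minimal period $T$. Then the return map is $\iota\cP_v$, where $\iota=\pm1$ is defined by $n(T)=\iota\,n(0)$, and $dy\,dp$ is the measure induced on the section by the Liouville measure. The geodesic is elliptic if $|\tr D\cP_0(0)|<2$ and non-hyperbolic if $|\tr D\cP_0(0)|\le2$.

\textbf{Jacobi fields.} The solution of $\ddot y+Ky=0$ with $(y,\dot y)(0)=z$ is $m(t)\cdot z$, for a curve $m:[0,T]\to\R^2$ with $\det(m,\dot m)=1$. Let $\theta(t)=\arg m(t)$, with $\theta(0)=0$. Then $\dot\theta=|m|^{-2}>0$, and two times are conjugate exactly when their values of $\theta$ differ by a multiple of $\pi$.

\subsection{Entropy and periodic orbits}

We use four published results.

\begin{theorem}[Pesin \cite{pesin}]\label{thm:pesin}
A smooth volume-preserving diffeomorphism or flow of a compact manifold has positive entropy with respect to volume if and only if its largest Lyapunov exponent is positive on a set of positive volume.
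\end{theorem}

\begin{theorem}[Berger and Turaev \cite{bt}]\label{thm:bt}
An area-preserving diffeomorphism of a closed disc with an elliptic fixed point in the interior is a $C^\infty$ limit of area-preserving diffeomorphisms of that disc with positive entropy with respect to area. The same holds for the identity.
\end{theorem}

\begin{theorem}[Meyer \cite{meyer}]\label{thm:meyer}
Let $f_\mu$ be a smooth family of area-preserving maps fixing $0$, with $\frac{d}{d\mu}\tr Df_\mu(0)\ne0$ at $\mu=0$. Suppose that a multiplier $\lambda$ of $f_0$ is a primitive $q$th root of unity, $q\ge5$. Write the normal form of $f_0$ in a complex coordinate as
\[
w\mapsto\lambda w\,(1+ic_1|w|^2+\cdots)+c_2\bar w^{\,q-1}+O(|w|^q),
\]
where the dots denote higher powers of $|w|^2$. If $c_1c_2\ne0$, then for small $\mu$ of one sign $f_\mu$ has an elliptic orbit of minimal period $q$, which tends to $0$ as $\mu\to0$.
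\end{theorem}

\begin{theorem}[Contreras and Mazzucchelli \cite{cm}]\label{thm:cm}
On a closed surface, the metrics that have an elliptic closed geodesic or an Anosov geodesic flow are $C^2$ dense.
\end{theorem}

\subsection{Inverse modified differential equations}

Let $\Psi_{h,f}$ be a consistent integrator with step $h$ for a vector field $f$, and let $\phi_{h,f}$ be the exact flow. The IMDE of \cite{imde} is the formal series $f_h=\sum_kh^kf_k$ with $\Psi_{h,f_h}=\phi_{h,f}$. If $f_h^{k-1}$ denotes the sum of the terms before $h^kf_k$, then
\begin{equation}\label{eq:imde}
f_k=\lim_{h\to0}h^{-k-1}\big(\phi_{h,f}-\Psi_{h,f_h^{k-1}}\big).
\end{equation}
When $f$ is Hamiltonian and the integrator is symplectic, the limit is locally Hamiltonian, since it is the leading term in the difference of two symplectic maps \cite{chv,imde}. The formal series of Theorem \ref{thm:formal} carries over the recursion (\ref{eq:imde}) and this observation.

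\section{Inverse modified metrics}\label{sec:imm}

Given an area-preserving map $Q$ close to $\cP_0$, we look for $v$ such that $\cP_v=Q$ on a small disc. We call $g_v$ an \emph{inverse modified metric} for $Q$.

\subsection{Admissible geodesics and scaling}\label{sec:scale}

A time $t\in(0,T)$ is \emph{simple} if $\gamma(t)\neq\gamma(t')$ for every other $t'\in[0,T]$. The simple times form an open set.

\begin{definition}
The geodesic $\gamma$ is admissible if every normal Jacobi field along it vanishes at some simple time. Equivalently, $\theta$ modulo $\pi$ takes every value on the simple times.
\end{definition}

For example, an embedded segment is admissible as soon as $\gamma(0)$ has a conjugate point before time $T$.

Fix an admissible $\gamma$. There is a smooth $\beta\ge0$, compactly supported in the simple times, with
\begin{equation}\label{eq:beta}
\sum_{t:\ \theta(t)\equiv\varphi\ (\mathrm{mod}\ \pi)}\beta(t)=1\qquad\text{for all }\varphi.
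\end{equation}
Indeed, by compactness we can first make the sum positive, and then divide $\beta(t)$ by the value of the sum at $\varphi=\theta(t)$. Choose $R$ so that $|m(t)\cdot z|<R$ on $[0,T]\times D_3$. Choose a cutoff $\kappa(y)$ equal to $1$ on $[-R,R]$ and supported in $[-R-1,R+1]$, and a compact set $I$ of simple times containing $\supp\beta$ in its interior. Put
\[
\Sigma_0=\supp\beta\times\supp\kappa,\qquad\Sigma=I\times[-R-2,R+2],
\]
and let $\cX$ be the space of smooth functions $V(t,y)$ supported in $\Sigma$.

For a small $\delta>0$, each $V\in\cX$ defines a smooth function $v$ on $M$ by
\begin{equation}\label{eq:v}
v(\Phi(t,\delta y))=\delta^2V(t,y),\qquad 0\le t\le T,\quad|y|\le R+2,
\end{equation}
with $v=0$ elsewhere. This is consistent for small $\delta$. Since $\Phi$ is an immersion and $I$ consists of simple times, compactness shows that a point coming from $\Sigma$ has no second preimage in the strip.

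Replacing $z$ by $\delta z$ in (\ref{eq:H}) gives the Hamiltonian $H_\delta(t,z,V(t,y))$, where
\[
H_\delta(t,z,u)=\delta^{-2}\Big(1-G(t,\delta y)\sqrt{1+\delta^2(2u-p^2)}\Big).
\]
On bounded sets this is smooth in all variables, including $\delta$ at $\delta=0$, and
\begin{equation}\label{eq:H0}
H_0=\tfrac12p^2+\tfrac12K(t)y^2-u.
\end{equation}
For small $\delta$ and $\norm{V}_2$, the flow $\psi_V(t,z)$ is defined on $[0,T]\times D_3$, and its first component $\chi_V$ satisfies $|\chi_V|<R$. We write
\[
F(V)(z)=\psi_V(T,z)=\delta^{-1}\cP_v(\delta z).
\]
From now on, $\Delta\subset D_1$ is a compact convex set with smooth boundary that contains $0$ in its interior.

\subsection{The defect and its correction}

The next lemma is a quantitative form of the fact that the defect is Hamiltonian to leading order.

\begin{lemma}\label{lem:defect}
Let $F,Q:\Delta\to\R^2$ be area-preserving. Put $e=F-Q$, $E=(DF)^{-1}e$ and
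\[
h(z)=\int_0^1\big(p\,E_1(\sigma z)-y\,E_2(\sigma z)\big)\,d\sigma .
\]
Then
\[
E(z)-X_h(z)=z\int_0^1\sigma\,\det De(\sigma z)\,d\sigma .
\]
\end{lemma}
\begin{proof}
We have $(DF)^{-1}=\operatorname{adj}DF$, whose columns are divergence-free. Hence $\dv E=\tr(\operatorname{adj}DF\cdot De)$. Expanding $\det(DF-De)=1=\det DF$ shows that this trace equals $\det De$. Now apply the radial homotopy formula to the form $E_1\,dp-E_2\,dy$, whose differential is $(\dv E)\,dy\wedge dp$.
\end{proof}

We next compute the effect of a correction $W\in\cX$. Put $a_V=-\partial_uH_\delta(t,\psi_V,V(t,\chi_V))$ and define the ray transform
\[
\cR_VW(z)=\int_0^Ta_V(t,z)\,W(t,\chi_V(t,z))\,dt .
\]
The first variation of the Hamiltonian is $\partial_uH_\delta\cdot W$. By variation of constants, and because each $\psi_V(t,\cdot)$ is symplectic,
\begin{equation}\label{eq:var}
F'(V)W=-D_zF(V)\,X_{\cR_VW}.
\end{equation}
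So the defect is removed to first order if $\cR_VW=h$. This equation is always solvable.

\begin{theorem}\label{thm:inverse}
There are $\delta_0,\varepsilon_0>0$ with the following property. Let $0<\delta<\delta_0$ and $\cV=\{V\in\cX:\norm{V}_{12}<\varepsilon_0\}$. For every $\Delta$, every $V\in\cV$ and every $h\in C^\infty(\Delta)$ there is a smooth $W$, supported in $\Sigma_0$, such that $\cR_VW=h$ on $\Delta$ and
\begin{equation}\label{eq:inverse}
\norm{W}_s\le C_s\big(\norm{h}_{s+5}+\norm{V}_{s+12}\norm{h}_3\big),\qquad s\ge0.
\end{equation}
The constants $C_s$ do not depend on $V$ or $h$.
\end{theorem}
\begin{proof}
See Appendix \ref{app:inverse}.
\end{proof}

\subsection{The formal series}

The analogue of the recursion (\ref{eq:imde}) is now available.

\begin{theorem}\label{thm:formal}
Let $Q_\epsilon:\Delta\to\R^2$ be a smooth family of area-preserving maps with $Q_0=F(0)$. There are $V_1,V_2,\ldots\in\cX$ such that, on $\Delta$ and for every $k$,
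\[
F(\epsilon V_1+\cdots+\epsilon^kV_k)=Q_\epsilon+O(\epsilon^{k+1}).
\]
\end{theorem}
\begin{proof}
Suppose that $V_1,\ldots,V_{k-1}$ are known, so that the defect is $e=\epsilon^ke_k+O(\epsilon^{k+1})$. Since $\det De=O(\epsilon^{2k})$, Lemma \ref{lem:defect} gives $e_k=D_zF(0)X_h$ for some $h$. Choose $V_k$ with $\cR_0V_k=h$. By (\ref{eq:var}), adding $\epsilon^kV_k$ cancels $\epsilon^ke_k$.
\end{proof}

\subsection{Discussion on uniqueness}

Unlike the coefficients of an IMDE, the $V_k$ are not unique. On the round sphere, for instance, every antipodally odd function has zero integral over all great circles. The weight $\beta$ selects one correction among many. Note also that nothing is prescribed outside $\Delta$. The modification does disturb the geodesics that cross its support in other directions, but this is harmless when the dynamics of interest stays in $\Delta$.

\section{Exact realization and positive entropy}\label{sec:exact}

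Each step in Theorem \ref{thm:formal} loses derivatives, and we do not claim that the series converges. Nevertheless, an exact inverse modified metric exists.

\begin{theorem}\label{thm:main}
Let $\gamma$ be admissible, and let $\delta$ and $\cV$ be as in Theorem \ref{thm:inverse}. For every $\Delta$, every $V_*\in\cV$, every integer $r$ and every $\varepsilon>0$, there is a $C^\infty$ neighbourhood $\mathcal U$ of $F(V_*)|_\Delta$ with the following property. For each area-preserving $Q\in\mathcal U$ there is $V\in\cV$ such that
\[
F(V)|_\Delta=Q,\qquad\norm{V-V_*}_r<\varepsilon .
\]
\end{theorem}
\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

Take $V_*=0$ and $\Delta=D_1$. The theorem then says that every area-preserving map sufficiently $C^\infty$ close to $\cP_0$ on $D_\delta$ equals $\cP_v$ there, for a $C^\infty$ small function $v$. By (\ref{eq:v}), $v$ is supported within distance $O(\delta)$ of $\gamma$.

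A given closed geodesic need not be admissible. It may have no conjugate points within one period, or it may cross itself at the wrong times. Passing to a nearby closed geodesic of longer period removes both obstacles and leads to our result on entropy.

\begin{theorem}\label{thm:entropy}
Let $(M,g)$ be a closed surface with a non-hyperbolic closed geodesic. Then every $C^\infty$ neighbourhood of $g$ contains a Riemannian metric, conformal to $g$, whose geodesic flow has positive Liouville entropy.
\end{theorem}
\begin{proof}
See Appendix \ref{app:entropy}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The round sphere}

For a great circle of the unit sphere, $T=2\pi$, $m(t)=(\cos t,\sin t)$ and $\cP_0$ is the identity. The great circle is admissible. By Theorem \ref{thm:main}, \emph{every} area-preserving diffeomorphism of $D_\delta$ that is $C^\infty$ close to the identity is a return map of a Riemannian metric close to the round one. Theorems \ref{thm:pesin} and \ref{thm:bt} then give the first part of the following statement.

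\begin{corollary}\label{cor:sphere}
There are metrics on $S^2$ of positive Liouville entropy arbitrarily $C^\infty$ close to the round metric. In particular, there is a smooth closed convex surface in $\R^3$, of everywhere positive curvature, whose geodesic flow has positive Liouville entropy.
\end{corollary}

The second part holds because a smooth metric of positive curvature on $S^2$ is induced by a smooth convex embedding \cite{nirenberg}.

\subsection{Flat tori and other surfaces}

The closed geodesics of a flat two-torus have no conjugate points, but they are non-hyperbolic. Theorem \ref{thm:entropy} therefore applies to every flat two-torus. For arbitrary metrics we obtain the following.

\begin{corollary}
On every closed surface, the metrics of positive Liouville entropy are $C^2$ dense.
\end{corollary}
\begin{proof}
Anosov geodesic flows have positive Liouville entropy by Theorem \ref{thm:pesin}. Combine this with Theorems \ref{thm:cm} and \ref{thm:entropy}.
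\end{proof}

\subsection{Higher dimensions}

\begin{corollary}\label{cor:high}
For every $n\ge2$, the round metric on $S^n$ and the flat metric on $\R^n/\Z^n$ are $C^\infty$ limits of Riemannian metrics of positive Liouville entropy.
\end{corollary}
\begin{proof}
See Appendix \ref{app:high}.
\end{proof}

\section{Summary}\label{sec:sum}

We have studied inverse modification of Riemannian metrics. The defect between a Poincar\'e map and a target is Hamiltonian to leading order, and conjugate points allow any such defect to be corrected by a conformal factor. Iterating the correction realizes the target exactly. As a result, positive Liouville entropy is compatible with positive curvature, and it appears arbitrarily close to the round and flat metrics.

Our metrics are smooth, and the construction does not give real analytic ones. The chaotic set may have very small volume, so the question of ergodicity in positive curvature is not addressed.

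Theorem \ref{thm:main} is specific to surfaces. In dimension $n\ge3$ a Poincar\'e map is generated by a function of $2n-2$ variables, while a metric consists of functions of only $n$ variables. It would be interesting to know whether a positively curved metric in these dimensions can have a set of positive volume on which all transverse Lyapunov exponents are nonzero.

\appendices

\section{Proof of Theorem \ref{thm:inverse}}\label{app:inverse}

\subsection{Calculus inequalities}

We use the standard interpolation, product, composition and inversion inequalities \cite[Part II, Section 2]{hamilton}. For $0\le j\le s$ with $s\ge1$, and for $N\ge1$,
\begin{equation}\label{eq:interp}
\norm{f}_j\le C\norm{f}_0^{1-j/s}\norm{f}_s^{j/s}\le C'\big(N^j\norm{f}_0+N^{j-s}\norm{f}_s\big).
\end{equation}
Also $\norm{f_1f_2}_s\le C(\norm{f_1}_s\norm{f_2}_0+\norm{f_1}_0\norm{f_2}_s)$. If $\norm{\phi}_1$ is bounded and $s\ge1$, then $\norm{f\circ\phi}_s\le C(\norm{f}_s+\norm{f}_1\norm{\phi}_s)$. If in addition $\phi$ is a diffeomorphism and $(D\phi)^{-1}$ is bounded, then $\norm{\phi^{-1}}_s\le C(1+\norm{\phi}_s)$.

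The flow of a vector field $X$ with bounded $C^1$ norm has $C^s$ norm at most $C_s(1+\norm{X}_s)$. This follows by differentiating the equation $s$ times and applying Gronwall's lemma, the lower order terms being bounded by induction and (\ref{eq:interp}). Consequently, for $V\in\cV$,
\begin{equation}\label{eq:flow}
\norm{\psi_V}_s+\norm{a_V}_s\le C_s(1+\norm{V}_{s+1})
\end{equation}
on $[0,T]\times D_3$. By (\ref{eq:H0}) and smooth dependence on parameters,
\begin{equation}\label{eq:close}
\norm{\chi_V-m\cdot z}_7+\norm{a_V-1}_7\to0\qquad\text{as }\delta+\norm{V}_{12}\to0.
\end{equation}

\subsection{Operators of order zero}

Let $B(z,z',\varphi)$ be smooth, $2\pi$-periodic in $\varphi$, and supported in $z,z'\in D_3$. For smooth $f$ define
\[
K_Bf(z)=\frac1{(2\pi)^2}\int_{\R^2}\Big(\int_{\R^2}e^{i\xi\cdot(z-z')}B(z,z',\arg\xi)f(z')\,dz'\Big)d\xi .
\]
The inner integral decreases rapidly in $\xi$.

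\begin{lemma}\label{lem:K}
There is $c_0>0$ such that, if $\norm{B}_4\le c_0$ and $h\in C_c^\infty(\R^2)$, the equation $f+K_Bf=h$ has a smooth solution with
\[
\norm{f}_{H^s}\le C_s\big(\norm{h}_{H^s}+\norm{B}_{s+4}\norm{h}_{L^2}\big),\qquad s\ge0.
\]
\end{lemma}
\begin{proof}
Expand
\[
B=\sum_{k\in\Z}\int_{\R^2}\hat B_k(z,\eta)\,e^{i\eta\cdot z'}e^{ik\varphi}\,d\eta,
\qquad|\hat B_k(z,\eta)|\le C\norm{B}_4(1+|k|+|\eta|)^{-4}.
\]
Let $U$ be the Fourier multiplier $e^{i\arg\xi}$, which is unitary on $L^2$. Then $K_Bf=\sum_k\int\hat B_k(\cdot,\eta)\,U^k(e^{i\eta\cdot}f)\,d\eta$, and so
\begin{equation}\label{eq:L2}
\norm{K_Bf}_{L^2}\le C\norm{B}_4\norm{f}_{L^2}.
\end{equation}
Choose $c_0\le1$ with $Cc_0\le1/2$.

Integration by parts gives $\partial_jK_Bf=K_B\partial_jf+K_{B_j}f$, where $B_j=(\partial_{z_j}+\partial_{z'_j})B$. Iterating this and using (\ref{eq:L2}), we obtain for $|\alpha|=s$
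\begin{equation}\label{eq:comm}
\norm{\partial^\alpha K_Bf-K_B\partial^\alpha f}_{L^2}\le C_s\sum_{j=1}^s\norm{B}_{4+j}\norm{f}_{H^{s-j}}.
\end{equation}
Give $H^s$ the equivalent norm $\sum_{|\alpha|\le s}\epsilon^{|\alpha|}\norm{\partial^\alpha f}_{L^2}$. For small $\epsilon$, depending on $B$ and $s$, the operator $K_B$ has norm at most $3/4$. Hence the $L^2$ solution $f$ belongs to every $H^s$. It satisfies $\norm{f}_{L^2}\le2\norm{h}_{L^2}$.

Differentiate the equation, invert $1+K_B$ on $L^2$, and use (\ref{eq:comm}):
\[
\norm{f}_{H^s}\le C_s\Big(\norm{h}_{H^s}+\sum_{j=1}^s\norm{B}_{4+j}\norm{f}_{H^{s-j}}\Big).
\]
Since $\norm{B}_4\le1$, interpolation bounds the $j$th term by
\[
C\norm{f}_{H^s}^{1-j/s}\big(\norm{B}_{s+4}\norm{f}_{L^2}\big)^{j/s}.
\]
As $j\ge1$, Young's inequality lets us absorb $\norm{f}_{H^s}$ into the left side.
\end{proof}

\subsection{Inversion of the ray transform}

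Write $\chi=\chi_V$ and $a=a_V$. For smooth $f$ supported in $D_2$ put
\begin{equation}\label{eq:ansatz}
W_f(t,y)=\frac{\beta(t)\kappa(y)}{(2\pi)^2}\int_\R|\tau|\Big(\int_{\R^2}e^{i\tau(y-\chi(t,z'))}f(z')\,dz'\Big)d\tau .
\end{equation}
This is the filter used in the classical inversion of generalized Radon transforms; compare \cite{beylkin}. The change of variables in Lemma \ref{lem:A} below is known as Kuranishi's trick. In both lemmas of this subsection, $\delta_0$ and $\varepsilon_0$ are taken small, so that (\ref{eq:close}) applies.

\begin{lemma}\label{lem:W}
The function $W_f$ is smooth and supported in $\Sigma_0$, and
\[
\norm{W_f}_s\le C_s\big(\norm{f}_{s+3}+\norm{V}_{s+5}\norm{f}_1\big).
\]
\end{lemma}
\begin{proof}
Let $m^\perp$ be the rotation of $m$ by a right angle. The map $z'\mapsto(\chi(t,z'),m^\perp(t)\cdot z')$ is $C^1$ close to an invertible linear map, so it is a diffeomorphism of $D_3$ onto its image. Push the density $f\,dz'$ forward by this map and integrate out the second coordinate. The result is a smooth density $w(t,y)\,dy$, supported in $|y|\le R$. The calculus inequalities give
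\[
\norm{w}_s\le C_s\big(\norm{f}_s+\norm{\chi}_{s+1}\norm{f}_1\big),\qquad s\ge1.
\]
The inner integral in (\ref{eq:ansatz}) equals $e^{i\tau y}\hat w(t,\tau)$, where $\hat w$ is the Fourier transform in $y$. Three integrations by parts make $|\tau|\hat w$ integrable, and the same applies to derivatives of $w$. Hence $\norm{W_f}_s\le C_s\norm{w}_{s+3}$, and (\ref{eq:flow}) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:A}
There is a smooth function $A(z,z',\varphi)$ on $D_3\times D_3\times\R$, $\pi$-periodic in $\varphi$ and independent of $f$, such that for $z\in D_3$
\begin{equation}\label{eq:RW}
\cR_VW_f(z)=\frac1{(2\pi)^2}\int\Big(\int e^{i\xi\cdot(z-z')}A(z,z',\arg\xi)f(z')\,dz'\Big)d\xi .
\end{equation}
It satisfies $\norm{A}_s\le C_s(1+\norm{V}_{s+3})$, and $\norm{A-1}_4\to0$ as $\delta+\norm{V}_{12}\to0$.
\end{lemma}
\begin{proof}
Write $\chi(t,z)-\chi(t,z')=\Gamma\cdot(z-z')$, with
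\[
\Gamma(t,z,z')=\int_0^1\nabla_z\chi\big(t,z'+\sigma(z-z')\big)\,d\sigma .
\]
By (\ref{eq:close}), $\Gamma$ is close to $m(t)$ and $d=\det(\Gamma,\partial_t\Gamma)$ is close to $1$. Let $\vartheta(t,z,z')$ be the branch of $\arg\Gamma$ close to $\theta(t)$. Then $\partial_t\vartheta=d/|\Gamma|^2$ is bounded below by a positive constant. Define
\[
A(z,z',\varphi)=\sum_{t:\ \vartheta(t,z,z')\equiv\varphi\ (\mathrm{mod}\ \pi)}\frac{a(t,z)\,\beta(t)}{d(t,z,z')}.
\]
To see that $A$ is smooth, compose $a\beta/d$ with the inverse of $t\mapsto\vartheta$ and extend the result by zero. The extension is smooth because $\beta$ has compact support in $(0,T)$. The function $A$ is the sum of its translates by multiples of $\pi$, and a bounded number of them is nonzero at each point.

The calculus inequalities give $\norm{A}_s\le C_s(1+\norm{\chi}_{s+2}+\norm{a}_s)$, and (\ref{eq:flow}) gives the stated bound. Moreover, $A$ depends continuously in $C^4$ on $(\chi,a)$ in $C^7$. For $(\chi,a)=(m\cdot z,1)$ we have $\Gamma=m$ and $d=1$, so $A=1$ by (\ref{eq:beta}). This proves the stated limit.

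It remains to prove (\ref{eq:RW}). Since $\kappa(\chi)=1$, the function $\cR_VW_f(z)$ is the limit as $\epsilon\downarrow0$ of the absolutely convergent integral
\[
\frac1{(2\pi)^2}\iiint e^{i\tau\Gamma\cdot(z-z')}e^{-\epsilon\tau^2}a(t,z)\beta(t)f(z')\,|\tau|\,d\tau\,dt\,dz'.
\]
For fixed $z,z'$ substitute $\xi=\tau\Gamma(t,z,z')$. The Jacobian has absolute value $|\tau|d$. The preimages of $\xi\ne0$ correspond to the times with $\vartheta\equiv\arg\xi$ modulo $\pi$. We obtain (\ref{eq:RW}) with each summand of $A$ multiplied by $\exp(-\epsilon|\xi|^2/|\Gamma|^2)$. The $z'$-derivatives of these factors are bounded uniformly in $\epsilon$ and $\xi$. The $z'$-integral therefore decreases rapidly in $\xi$, uniformly in $\epsilon$, and dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Fix a cutoff $\kappa_1$ supported in $D_2$ and equal to $1$ on $D_1$, and a cutoff $\kappa_2$ supported in the interior of $D_3$ and equal to $1$ on $D_2$. Put
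\[
B=\kappa_1(z)\,(A-1)\,\kappa_2(z').
\]
By Lemma \ref{lem:A} we can choose $\delta_0$ and $\varepsilon_0$ so that $\norm{B}_4\le c_0$. This choice does not involve $\Delta$.

Extend $h$ to a function $\tilde h$ supported in $D_2$, by a linear operator that is bounded in every $C^s$ \cite{seeley}. Solve $f+K_Bf=\tilde h$ by Lemma \ref{lem:K}. The equation shows that $f$ is supported in $D_2$, so $\kappa_2f=f$. By (\ref{eq:RW}) and Fourier inversion,
\[
\cR_VW_f=f+K_Bf=h\qquad\text{on }\Delta .
\]
Let $W$ be the real part of $W_f$. Lemmas \ref{lem:K} and \ref{lem:A} and the Sobolev inequality give
\[
\norm{f}_{s+3}\le C_s\norm{f}_{H^{s+5}}\le C_s'\big(\norm{h}_{s+5}+\norm{V}_{s+12}\norm{h}_0\big),
\qquad\norm{f}_1\le C\norm{f}_{H^3}\le C'\norm{h}_3 .
\]
Inserting these bounds into Lemma \ref{lem:W} yields (\ref{eq:inverse}).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

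We use a Nash--Moser iteration with an approximate inverse in the sense of Zehnder \cite{zehnder}, arranged as in \cite{saintraymond}. We may assume that $r\ge12$ and that the ball $\mathcal B=\{V\in\cX:\norm{V-V_*}_r<\varepsilon\}$ lies in $\cV$. All targets considered satisfy $\norm{Q-F(V_*)}_{12}\le1$. Norms of $Q$, of $F(V)$ and of defects are taken on $\Delta$.

\subsection{One correction}

For $V\in\mathcal B$ let $e=F(V)-Q$. Define $h$ by Lemma \ref{lem:defect} and $W$ by Theorem \ref{thm:inverse}. Lemma \ref{lem:defect} and (\ref{eq:var}) give
\begin{equation}\label{eq:approx}
\norm{e+F'(V)W}_0\le C\norm{e}_1^2 .
\end{equation}
The product inequality and (\ref{eq:flow}) give $\norm{h}_s\le C_s(\norm{e}_s+\norm{V}_{s+2}\norm{e}_0)$. Hence (\ref{eq:inverse}) implies
\[
\norm{W}_s\le C_s\big(\norm{e}_{s+5}+\norm{V}_{s+12}\norm{e}_3\big).
\]
Since $\norm{V}_{12}$ and $\norm{e}_3$ are bounded, it follows that
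\begin{equation}\label{eq:Wbounds}
\norm{W}_0\le C\norm{e}_5,\qquad
\norm{e}_s+\norm{W}_s\le C_s\big(1+\norm{V}_{s+12}+\norm{Q}_{s+12}\big).
\end{equation}
For any $Y\in\cX$, the first and second variational equations and Gronwall's lemma give
\begin{equation}\label{eq:taylor}
\norm{F'(V)Y}_0\le C\norm{Y}_1,\qquad
\norm{F(V+Y)-F(V)-F'(V)Y}_0\le C\norm{Y}_2^2,
\end{equation}
where the second inequality requires $V+Y\in\mathcal B$.

\subsection{Truncation}

Let $\zeta\in\cX$ equal $1$ on $\Sigma_0$. Let $\varrho$ be a real Schwartz function on $\R^2$ whose Fourier transform is $1$ near the origin. For $N\ge1$ put $S_NW=\zeta\cdot(N^2\varrho(N\,\cdot)*W)\in\cX$. If $W$ is supported in $\Sigma_0$, then $W=\zeta W$, and the usual convolution estimates give
\begin{equation}\label{eq:smooth}
\norm{S_NW}_{s+j}\le C_{s,j}N^j\norm{W}_s,\qquad
\norm{W-S_NW}_1\le C_sN^{1-s}\norm{W}_s\quad(s\ge1).
\end{equation}
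Take $N_0\ge2$ and $N_{k+1}=N_k^{3/2}$. Starting from $V_0=V_*$, define
\[
V_{k+1}=V_k+S_{N_k}W_k,
\]
where $e_k$ and $W_k$ are the defect and the correction at $V_k$. Put $M_k(s)=1+\norm{V_k}_s+\norm{Q}_s$. The constants below do not depend on $k$, $N_0$ or $Q$.

Suppose that $V_0,\ldots,V_k\in\mathcal B$. For $s\ge12$ and $j<k$, (\ref{eq:Wbounds}) and (\ref{eq:smooth}) give $M_{j+1}(s)\le C_sN_j^{12}M_j(s)$. We have $N_0\cdots N_{k-1}\le N_k^2$, and $C_s^k/N_k$ is bounded. Therefore $M_k(s)\le C_sN_k^{25}M_0(s)$, and (\ref{eq:Wbounds}) gives
\begin{equation}\label{eq:high}
\norm{e_k}_s+\norm{W_k}_s\le C_sN_k^{25}M_0(s+12)\qquad\text{for all }s\ge0.
\end{equation}
For an integer $\nu\ge31$ put
\[
s=2\nu+26,\qquad M^{(\nu)}=M_0(s+12),\qquad x_k=\norm{e_k}_0+N_k^{-2\nu}M^{(\nu)}.
\]
By (\ref{eq:interp}) and (\ref{eq:high}), $\norm{e_k}_5\le C_\nu N_k^5x_k$. By (\ref{eq:Wbounds}), (\ref{eq:smooth}) and (\ref{eq:high}),
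\begin{equation}\label{eq:step}
\norm{V_{k+1}-V_k}_j\le C_{\nu,j}N_k^{j+5}x_k,\qquad
\norm{W_k-S_{N_k}W_k}_1\le C_\nu N_k^{-2\nu}M^{(\nu)}.
\end{equation}
If also $V_{k+1}\in\mathcal B$, then (\ref{eq:taylor}) gives
\[
e_{k+1}=\big(e_k+F'(V_k)W_k\big)-F'(V_k)(W_k-S_{N_k}W_k)+O\big(\norm{V_{k+1}-V_k}_2^2\big)
\]
in $C^0$. Using (\ref{eq:approx}), (\ref{eq:taylor}) and (\ref{eq:step}), we conclude that
\begin{equation}\label{eq:rec}
\norm{e_{k+1}}_0\le C_\nu\big(N_k^{14}x_k^2+N_k^{-2\nu}M^{(\nu)}\big).
\end{equation}
Finally, $\nu\ge31$ implies
\begin{equation}\label{eq:gain}
N_k^{14-2\nu}\le N_{k+1}^{-\nu-1}.
\end{equation}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\nu_0=r+31$ and
\[
\mathcal U=\big\{Q:\ \norm{Q-F(V_*)}_{2\nu_0+38}<N_0^{-\nu_0}\big\}.
\]
On $\mathcal U$, the number $M^{(\nu_0)}$ is bounded independently of $N_0$. We claim that, for large $N_0$, all $V_k$ lie in $\mathcal B$ and $\norm{e_k}_0\le N_k^{-\nu_0}$.

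The claim holds for $k=0$. Assume it up to $k$. Then $x_j\le CN_j^{-\nu_0}$ for $j\le k$, and (\ref{eq:step}) gives
\[
\norm{V_{k+1}-V_*}_r\le C\sum_{j\ge0}N_j^{-1}<\varepsilon/2
\]
if $N_0$ is large. So (\ref{eq:rec}) applies. With (\ref{eq:gain}) it gives $\norm{e_{k+1}}_0\le CN_{k+1}^{-\nu_0-1}\le N_{k+1}^{-\nu_0}$, again if $N_0$ is large. Both conditions on $N_0$ are independent of $k$ and of $Q\in\mathcal U$. This proves the claim.

Now fix $Q$, so that every $M^{(\nu)}$ is a finite constant. If $\norm{e_k}_0=O(N_k^{-\nu})$ as $k\to\infty$ for some $\nu\ge\nu_0$, then (\ref{eq:rec}) and (\ref{eq:gain}) give $\norm{e_k}_0=O(N_k^{-\nu-1})$. The estimate therefore holds for every $\nu$. By (\ref{eq:step}), $V_k$ converges in every $C^j$. The limit $V$ belongs to $\cX$, and it satisfies $\norm{V-V_*}_r\le\varepsilon/2$ and $F(V)=Q$ on $\Delta$.
\end{proof}

\section{Proof of Theorem \ref{thm:entropy}}\label{app:entropy}

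\subsection{Choice of the closed geodesic}

\begin{lemma}\label{lem:choice}
If $g$ has a non-hyperbolic closed geodesic, then some conformal metric arbitrarily $C^\infty$ close to $g$ has an elliptic closed geodesic that is admissible on its minimal period.
\end{lemma}
\begin{proof}
Let $\gamma$ be non-hyperbolic, with minimal period $T$. It cannot pass through a point twice in the same direction, by minimality. Nor can it do so in opposite directions, since its velocity would then vanish halfway between the two times. So its self-intersections are transverse, and only finitely many times in $(0,T)$ are not simple.

We use the perturbations of Klingenberg and Takens \cite{kt}. Let $b(t)$ be compactly supported in the simple times and let $k\ge2$. Take $v=-\mu\,b(t)y^k/k$, multiplied by a fixed cutoff in $y$. Then $\gamma$ remains a unit speed geodesic, and $v\to0$ in $C^\infty$ as $\mu\to0$. By (\ref{eq:H}), the Hamiltonian changes by $\mu\,by^k/k+O(|z|^{k+1})$.

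For $k=2$ this replaces $K$ by $K+\mu b$. For $k\ge3$ it gives
\begin{equation}\label{eq:jet}
\cP_v=\cP_0\circ\big(\mathrm{id}+\mu X_h+O(|z|^k)\big),\qquad h(z)=\frac1k\int b(t)\,(m(t)\cdot z)^k\,dt .
\end{equation}
Every homogeneous polynomial $h$ of degree $k$ arises in this way. Indeed, a linear functional that annihilates all these integrals annihilates $(\xi\cdot z)^k$ for an open set of directions $\xi$. It then does so for all $\xi$, and hence vanishes.

\emph{Step 1: ellipticity.} Take $k=2$ and $b\ge0$, $b\ne0$. The linearized return map $L(\mu)$ satisfies
\[
L'(0)=L(0)JS,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad S=\int b\,mm^{T}dt,
\]
and $S$ is positive definite. For $L\in SL_2(\R)$, the symmetric part of $LJ$ has determinant $1-(\tr L)^2/4$, and it vanishes only for $L=\pm1$. So it is semidefinite and nonzero when $L$ is non-hyperbolic and $L\ne\pm1$. In that case
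\begin{equation}\label{eq:trace}
\frac{d}{d\mu}\tr L(\mu)\Big|_{\mu=0}\ne0 .
\end{equation}
If $L(0)=\pm1$, then $(\tr L(\mu))^2-4=-4\mu^2\det S+O(\mu^3)$. In both cases an arbitrarily small $\mu$ makes $\gamma$ elliptic.

\emph{Step 2: many conjugate points.} Continue $m$ and $\theta$ to all $t\ge0$. Ellipticity makes $m$ bounded, so $\theta(t)\to\infty$. Choose $q_0\ge5$ with $\theta(q_0T)>2\pi$. This inequality persists under small changes of the metric and of the geodesic segment.

By (\ref{eq:trace}), a small perturbation with $k=2$ makes the multipliers primitive $q$th roots of unity for some $q\ge q_0$. Let $w$ be a complex linear coordinate in which the linear part is a rotation. Apply (\ref{eq:jet}) with $h=|w|^4$, and then with $h=\operatorname{Re}w^q$. Arbitrarily small perturbations of these two kinds make the coefficients $c_1$ and $c_2$ of Theorem \ref{thm:meyer} nonzero. Neither changes the linear part, and the second does not change $c_1$.

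Now perturb once more with $k=2$. By (\ref{eq:trace}) and Theorem \ref{thm:meyer}, we obtain an elliptic closed geodesic whose minimal period is close to $qT$ and which is close to the $q$-fold iterate of $\gamma$. Rename it $\gamma$, with minimal period $T$. Then $\theta(T)>2\pi$.

\emph{Step 3: admissibility.} Take $k=2$ and $b\ge0$, with $b$ not identically zero between any two consecutive non-simple times of the new geodesic. For small $\mu>0$, the geodesic stays elliptic and $\theta(T)>2\pi$. Moreover, no two non-simple times $t<t'$ satisfy $\theta(t')-\theta(t)=\pi$. If this equality fails at $\mu=0$, it still fails by continuity. If it holds at $\mu=0$, Sturm's comparison theorem moves the first conjugate time of $t$ strictly before $t'$.

For each $\varphi\in(0,\pi]$, the values $\varphi$ and $\varphi+\pi$ are both attained by $\theta$ in $(0,T)$. At least one of the two times is simple. Hence $\gamma$ is admissible.
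\end{proof}

\subsection{Insertion of a chaotic map}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Lemma \ref{lem:choice} we may assume that $g$ has an elliptic admissible closed geodesic. Fix $\delta$ as in Theorem \ref{thm:inverse}. The rescaled return map $\iota F(0)$ has an elliptic fixed point at $0$.

We first create an invariant disc. Given an integer $r$, compose $\iota F(0)$ with a small linear area-preserving map so that its rotation angle becomes an irrational multiple of $\pi$. By the Birkhoff normal form, in a local area-preserving chart the resulting map is $f_1\circ f_2$, where $f_1$ preserves the circles about $0$ and $f_2=\mathrm{id}+O(|z|^{r+3})$. The map $f_2$ has a generating function $yp'+S(y,p')$, with $S$ vanishing to order $r+4$. Cut $S$ off to zero near $0$, at scale $\rho$. This changes the map only near $0$, and by $O(\rho)$ in $C^r$.

Since $r$ is arbitrary, $\iota F(0)|_{D_1}$ is a $C^\infty$ limit of area-preserving maps that have an elliptic fixed point at $0$ and preserve, near $0$, a smooth function with a nondegenerate minimum there. By Theorem \ref{thm:main} with $\Delta=D_1$, we can realize such a map as $\iota F(V_*)$, with $V_*\in\cV$ arbitrarily small.

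Let $\Delta$ now be a small sublevel set of the preserved function. It is convex, has smooth boundary, and is invariant under $\iota F(V_*)$. By Theorem \ref{thm:bt}, $\iota F(V_*)|_\Delta$ is a $C^\infty$ limit of area-preserving diffeomorphisms $\hat f$ of $\Delta$ with positive entropy. Apply Theorem \ref{thm:main} at $V_*$ to $Q=\iota\hat f$. We obtain $V$, arbitrarily close to $V_*$, with $\iota F(V)|_\Delta=\hat f$.

Define $v$ by (\ref{eq:v}). As $\delta$ is fixed, $g_v$ is arbitrarily $C^\infty$ close to $g$. Its geodesic flow has an invariant solid torus with cross-section $\delta\Delta$, and the return map is $\hat f$ up to scaling. The return time is bounded above and below. By Theorem \ref{thm:pesin}, $\hat f$ has a positive Lyapunov exponent on a set of positive area. The orbits through this set have positive Liouville measure and a positive exponent for the flow. Theorem \ref{thm:pesin} now gives positive Liouville entropy.
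\end{proof}

\section{Proof of Corollary \ref{cor:high}}\label{app:high}

\begin{proof}
The case $n=2$ follows from Theorem \ref{thm:entropy}, so let $n\ge3$. Write $g$ for the round metric on $S^2$, and take $g_v$ as in Corollary \ref{cor:sphere}. Outside a great subsphere of codimension three, the round $S^n$ is the warped product $\hat g+\cos^2\!\rho\;g$. Here $\hat g$ is the metric of an open hemisphere of dimension $n-2$, and $\rho$ is the distance from its pole. Consider
\[
\hat g+\cos^2\!\rho\;\big(1+2\eta(\rho)v\big)\,g,
\]
where $\eta=1$ for $\rho\le\pi/4$ and $\eta=0$ for $\rho\ge\pi/3$. This is a smooth metric on $S^n$, and it tends to the round one as $v\to0$.

In the region $\rho<\pi/4$ it is a warped product with fibre $(S^2,g_v)$. There, the fibre component $\omega(t)$ of a unit speed geodesic is a reparametrized geodesic of $g_v$. The Clairaut quantity $c=\cos^2\!\rho\,|\dot\omega|_{g_v}$ is constant, and $c\le\cos\rho$. The unit vectors in this region with $c\ge9/10$ therefore form a compact invariant set $\mathcal O$.

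Let $\Pi$ send such a vector to $(\omega,\dot\omega/|\dot\omega|_{g_v})$. On the interior of $\mathcal O$, this is a submersion onto the unit tangent bundle of $(S^2,g_v)$. If $\hat\phi_t$ and $\phi_t$ denote the geodesic flows on $S^n$ and $S^2$, then
\[
\Pi(\hat\phi_t(x))=\phi_{\tau(t,x)}(\Pi(x)),\qquad\tau(t,x)\ge9t/10\quad(t\ge0).
\]
Differentiate in $x$ and work modulo the direction of the flow $\phi_t$, which removes the term containing $d\tau$. Since $D\Pi$ is bounded on $\mathcal O$ and is onto, $\hat\phi_t$ has a positive exponent at every interior point $x$ for which $\phi_t$ has a positive exponent at $\Pi(x)$. These points form a set of positive measure, and Theorem \ref{thm:pesin} applies.

For the torus, take the product of a metric on $\R^2/\Z^2$ given by Theorem \ref{thm:entropy} with the flat $\R^{n-2}/\Z^{n-2}$. The same argument applies with $\cos\rho$ replaced by $1$.
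\end{proof}

\end{document}
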